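\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Cht}{Cht}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
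\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\pH}{{}^{p}H}
\newcommand{\ug}{\underline{\gamma}}

\title{Two-sided cells and the monodromy of Langlands parameters in depth zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the monodromy of the Genestier--Lafforgue parameter of every depth zero supercuspidal representation of a group that splits over an unramified extension. The answer is given by a two-sided cell of an endoscopic affine Weyl group, and the proof combines nearby cycles with a nonvanishing theorem for shtukas on the projective line. As an application, at a place of depth zero we bound the image of inertia for every cuspidal automorphic representation, and we determine it exactly when the global parameter is pure.
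\end{abstract}

\maketitle

\section{Introduction}

Drinfeld's shtukas are the source of the Galois representations attached to automorphic forms over a function field $K$. For an arbitrary connected reductive group $G$ over $K$, V.~Lafforgue \cite{Laf} used their cohomology to decompose the space of cusp forms into summands $\mathfrak{H}_\sigma$, indexed by semisimple $\ell$-adic Langlands parameters $\sigma$. Suppose that $\pi$ occurs in $\mathfrak{H}_\sigma$. Genestier and Lafforgue \cite{GL} showed that the semisimplification of $\sigma$ at a place $v$ is a parameter $\lambda_{\pi_v}$ depending only on $\pi_v$, and Li-Huerta \cite{LH} identified it with the Fargues--Scholze parameter. For an essentially tempered representation $\tau$, Gan, Harris and Sawin \cite{GHS} completed $\lambda_\tau$ to an essentially tempered Weil--Deligne parameter $(\lambda_\tau,N_\tau)$. These constructions do not say what the monodromy $N_\tau$ is.

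Let $\gamma$ be an element of the inertia group at $v$ lifting a topological generator of tame inertia. For split $G$, Salmon \cite{Sa1} proved that if $\pi_v$ has a vector fixed by a parahoric subgroup $Q$, then $\sigma$ is tame at $v$ and $\sigma(\gamma)$ lies in the closure of a unipotent class. This class corresponds to the two-sided cell of the longest element of the Weyl group of $Q$. We extend his theorem to all representations of depth zero, and we complement the upper bound by an equality.

Let $Q^+$ be the pro-unipotent radical of $Q$, and let $\chi$ be any irreducible representation of the finite reductive group $Q/Q^+$. Lusztig's classification attaches to $\chi$ a semisimple element $s\in\hG$ and a two-sided cell in a finite parabolic subgroup of the affine Weyl group associated with $\hH=Z_{\hG}(s)^\circ$. This cell lies in an affine cell, which corresponds to the class of a unipotent element $u\in\hH$. We write $\cC_\chi$ for the conjugacy class of $su$ in $\hG$ (Definition~\ref{def:class}). Fix an isomorphism $\overline{\mathbb{Q}}_\ell\cong\mathbb{C}$, and call $\sigma$ \emph{pure} if the local system $\Ad\circ\sigma$ is pure of weight zero. This holds if $\sigma$ is irreducible, or if $\pi$ is tempered at almost all places.

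\begin{theorem}\label{thm:main}
Let $G$ be a connected reductive group over $K$ that splits over an unramified extension of $K_v$. Let $\pi$ be a cuspidal automorphic representation with central character of finite order, occurring in $\mathfrak{H}_\sigma$. Suppose that $\pi_v^{Q^+}$ contains $\chi$.
\begin{enumerate}
\item (Theorem~\ref{thm:upper}) The parameter $\sigma$ is tame at $v$, and $\sigma(\gamma)\in\overline{\cC_\chi}$.
\item (Theorem~\ref{thm:exact}) Every supercuspidal representation $\tau$ of $G(K_v)$ containing $\chi$ satisfies
\[ \lambda_\tau(\gamma)\exp(N_\tau)\in\cC_\chi. \]
If $\pi_v$ is supercuspidal and $\sigma$ is pure, then $\sigma(\gamma)\in\cC_\chi$.
\item (Corollary~\ref{cor:all}) If $\sigma$ is pure, the class of $\sigma(\gamma)$ is given by an explicit formula in terms of the cuspidal support of $\pi_v$.
\end{enumerate}
\end{theorem}

There is no condition on the characteristic or on the size of the residue field. Salmon's theorem is part (1) for $\chi=1$. Part (2) says, for example, that the supercuspidal representations of $\mathrm{Sp}_4$ induced from $\theta_{10}$ have subregular monodromy in $\mathrm{SO}_5$. Those induced from the cuspidal unipotent representations of $E_8(\Fq)$ have monodromy $E_8(a_7)$. In general $N_\tau=0$ exactly when $s$ is regular (Corollary~\ref{cor:regular}). Purity cannot be dropped in (2). The trivial representation of the unit group of a division algebra is cuspidal and has no monodromy, whereas $\cC_\chi$ is the regular unipotent class at a place where the algebra remains a division algebra.

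The semisimple part of $\sigma(\gamma)$ is already understood. In depth zero it was related to Lusztig series by Eteve \cite{Et} and Salmon \cite{Sa2}, and Cotner and Feng \cite{CF} treat Yu's supercuspidal representations. For unipotent $\chi$, part (1) follows by combining the nearby cycles methods of \cite{Sa1,Sa2,Et} with Bezrukavnikov's theorem \cite{Bez}, and we claim no novelty in that case. For globally generic representations of exceptional groups, \cite{OAI} matches the global monodromy with that of a local completion, without computing either. Zhu \cite{Zhu} constructs parameters in depth zero from the categorical trace of the affine Hecke category, where cells also appear. Comparing his construction with excursion operators is a separate problem (see \cite{GHILZ}), and we do not use it. To our knowledge, the bound on the unipotent part in arbitrary Lusztig series and the equalities (2) and (3) are new.

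The key step is a lower bound. For a suitable simple perverse sheaf $L$ in the cell of $\chi$, we find a class in the cohomology of shtukas on $\mathbb{P}^1$ with coefficients in $L$ that survives under \emph{every} embedding of $L$ in another perverse sheaf. The class is taken in an extreme degree, as in Lusztig's truncated convolution \cite{Lu17}. Since nearby cycles commute with pushforward \cite{Sa1,EX}, we obtain an automorphic function that satisfies the equations of $\overline{\cC_\chi}$ and no others.

We do not treat positive depth, or groups that are split only by ramified extensions. The theorem determines the absolute values of Frobenius, but not its compact part. When $\chi$ is not a supercuspidal type, we prove that (1) is optimal for compactly supported automorphic functions (Theorem~\ref{thm:sharp}), but not that a cusp form attains it.

Section~\ref{sec:cells} recalls the theory of cells. Section~\ref{sec:monodromy} extends Bezrukavnikov's computation of monodromy to monodromic sheaves, and Section~\ref{sec:shtukas} transports it to shtukas. The lower bound is proved in Section~\ref{sec:line}, and the main theorem in Section~\ref{sec:parameters}.

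\section{Monodromic Hecke categories and two-sided cells}\label{sec:cells}

Put $\Lambda=\overline{\mathbb{Q}}_\ell$. Derived categories are taken with their stable enhancements. Let $E=\Fq(\!(t)\!)$ and $k=\overline{\mathbb{F}}_q$, and let $G$ be a connected reductive group over $E$ that splits over $k(\!(t)\!)$. Its loop group $LG$ over $k$ has a Frobenius endomorphism $\Fr$. Let $\bQ\subset LG$ be the parahoric whose fixed points are $Q$, and put $\sM=\bQ/\bQ^+$. Choose a $\Fr$-stable Iwahori $\bI\subset\bQ$. Its image in $\sM$ is a Borel subgroup $\mathsf{B}=T\mathsf{U}$. Put $r=\dim T$ and $\tW=X_*(T)\rtimes W_G$.

For Kummer local systems $\theta,\theta'$ on $T$, let $\cH_{\theta,\theta'}$ be the category of bounded constructible complexes on $\bI^+\backslash LG/\bI^+$ that have bounded support and are $(T,\theta)$-equivariant on the left and $(T,\theta')$-equivariant on the right. Convolution $*$ is defined using $LG\times^{\bI}LG\to LG$. For $w\in\tW$ with $w\theta'=\theta$ there are standard, costandard and simple perverse sheaves $\Delta_w,\nabla_w,L_w$. We normalize them to have stalk at $w$ in degree $-\ell(w)$, and we let the context determine $\theta$ and $\theta'$. The objects supported on $\bQ$ form the \emph{finite} Hecke category.

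Define $s_\theta\in\widehat{T}$ by requiring $\nu(s_\theta)$ to be the monodromy of $\gamma$ on $\nu^*\theta$, for $\nu\in X_*(T)$. Conventions for this bijection differ by inversion. We take the one for which Lemma~\ref{lem:class} holds for $G=T$, so that Theorem~\ref{thm:main} for a torus is class field theory. Put $\hH=Z_{\hG}(s_\theta)^\circ$ and $\tW_\theta=X_*(T)\rtimes W_{\hH}$. The following facts are standard; see \cite{Lu94,DLYZ}, and \cite{LY} for the finite category.

\begin{proposition}\label{prop:hecke}\leavevmode
\begin{enumerate}
\item We have $\Delta_x*\Delta_y\cong\Delta_{xy}$ when lengths add, and $\nabla_{x^{-1}}$ is inverse to $\Delta_x$. Every object $\cK$ has the monoidal dual $\cK^\vee=\mathrm{inv}^*\mathbb{D}\cK$.
\item In the Grothendieck ring of mixed objects of $\cH_{\theta,\theta}$, with a variable $z$ recording weights, the $L_w$ with $w\in\tW_\theta$ span the affine Hecke algebra $\mathbb{H}_\theta$ of $\tW_\theta$ over $\mathbb{Z}[z^{\pm1}]$. They form its Kazhdan--Lusztig basis, and the $\Delta_w$ form its standard basis.
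\item Every simple object of $\cH_{\theta,\theta'}$ has the form $L_w*L_x$, where $w\in\tW_\theta$ and $\Delta_x=L_x=\nabla_x$. Convolution with such an $L_x$ is a $t$-exact equivalence.
\end{enumerate}
\end{proposition}

By a \emph{constituent in degree $i$} of a complex we mean a simple subquotient of its perverse cohomology $\pH^i$. For simple objects, write $L'\le L$ if $L'$ is a constituent of some $\cK*L*\cK'$. The equivalence classes of this preorder are the \emph{cells}. By Proposition~\ref{prop:hecke}, a cell meeting $\cH_{\theta,\theta'}$ corresponds to a $\pi_0(Z_{\hG}(s_\theta))$-orbit of two-sided cells of $\tW_\theta$. The results of \cite{Lu87} therefore apply:
\begin{itemize}
\item $L$ and $L^\vee$ lie in the same cell.
\item Lusztig's $a$-function is constant on cells. If $L_1,L_2$ are simple and $L_3$ is a constituent of $L_1*L_2$ in degree $i$, then $|i|\le a(L_3)$.
\item The same holds in the finite category. Each finite cell lies in an affine cell with the same $a$-value.
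\end{itemize}

Let $\Theta_\nu\in\mathbb{H}_\theta$ be the Bernstein elements. They are multiplicative in $\nu$ and equal $[\Delta_{t^\nu}]$ for dominant $\nu$. Through them, the characters of $\hH$ give central elements of $\mathbb{H}_\theta$.

\begin{theorem}[Lusztig {\cite[Theorems 4.2 and 4.8]{Lu89}}]\label{thm:cells}
The two-sided cells $c$ of $\tW_\theta$ are in bijection with the classes of unipotent elements $u\in\hH$, and $a(c)$ is the dimension of the Springer fiber of $u$. Let $h$ be a Jacobson--Morozov cocharacter of $u$. There is a nonzero $\mathbb{Z}[z^{\pm1}]$-linear map
\[ \delta\colon\mathbb{H}_{\theta,\le c}/\mathbb{H}_{\theta,<c}\to\Lambda[z^{\pm1}] \]
such that $\delta([L_w])\in\Lambda$ for $w\in c$, and $\delta(bx)=b(h(z))\delta(x)$ for every character $b$ of $\hH$.
\end{theorem}

Indeed, the cell module is identified with $J_c[z^{\pm1}]$, where $J_c$ is the asymptotic ring, and $\delta$ is the character of a simple $J_c$-module with trivial semisimple parameter. One passes from simply connected groups to general $\hH$ by an isogeny. For the cell $c$ containing $L_w$ with $w\in\tW_\theta$, we let $\cC_c$ be the $\hG$-conjugacy class of $s_\theta u$.

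Call $(\theta,\theta')$, and the objects of $\cH_{\theta,\theta'}$, \emph{balanced} if $\theta=\Fr^*\theta'$. If $\cK$ is balanced and supported on $\bQ$, its pullback along $m\mapsto m^{-1}\Fr(m)$ descends to $\sM/\mathsf{B}$. Let $R(\cK)$ be the cohomology of the descended complex, and put
\[ R_\chi(\cK)=(R(\cK)\otimes\chi)^{\sM(\Fq)}. \]
For simple $L$, the complex $R(L)$ is the intersection cohomology of the closure of a Deligne--Lusztig variety with coefficients in a local system, and $R(\mathbb{D}L)=R(L)^*$.

\begin{theorem}[Lusztig \cite{Lu84,Lu17}]\label{thm:families}
For every irreducible representation $\chi$ of $\sM(\Fq)$ there is a unique finite cell $\mathbf{c}$ with the following properties, where $a=a(\mathbf{c})$.
\begin{enumerate}
\item If $L$ is simple and $R_\chi(L)\ne0$, then $\mathbf{c}\le L$ in the finite category.
\item There is a balanced $L\in\mathbf{c}$ with $R^{a}_\chi(L)\neq0$, and hence, by hard Lefschetz, $R^{-a}_\chi(L)\ne0$.
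\end{enumerate}
\end{theorem}

\begin{definition}\label{def:class}
We put $\cC_\chi=\cC_c$, where $c$ is the affine cell containing $\mathbf{c}$.
\end{definition}

\section{The monodromy of nearby cycles on a cell}\label{sec:monodromy}

Now let $E=K_v$, let $C$ be the curve with function field $K$, and let $\bar v$ be a $k$-point above $v$. Let $\mathcal{I}$ be a smooth affine model of $G$ over $C$ which is the Iwahori model at $v$. For a finite set $J$, let $\Hk_J$ classify legs $(x_j)_{j\in J}$ near $\bar v$, two $\mathcal{I}$-bundles on the formal neighborhood of $\bar v$ and the legs, and an isomorphism between them away from these points. Each bundle gives a $T$-torsor at $\bar v$. We work with \emph{twisted} sheaves, that is, $(\theta,\theta')$-equivariant sheaves on the product of the two torsors. Locally these are ordinary sheaves.

For $W\in\Rep(\hG^J)$, let $\mathcal{S}_W$ be the Satake sheaf. Where the legs avoid $v$, each $\cK\in\cH_{\theta,\theta'}$ gives a twisted sheaf $\mathcal{S}_W\boxtimes\cK$. Where all the legs equal $\bar v$, twisted sheaves are objects of $\cH_{\theta,\theta'}$.

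Let $\bar S$ be the normalization of the strict henselization of $C$ at $\bar v$ in a separable closure of its fraction field. Let $B_J$ be the strict henselization of the power $\bar S^J$ over $k$ at its closed point, and let $B_J^\circ$ be the locus where every coordinate is generic. Write $j$ and $i$ for the inclusions of the parts over $B_J^\circ$ and over the closed point. We put $\Upsilon_J=i^*Rj_*$ and
\[ \cZ_{J,W}(\cK)=\Upsilon_J(\mathcal{S}_W\boxtimes\cK). \]
As usual, this is first defined with torsion coefficients. It carries an action of $I_E^J$, where $I_E$ is the inertia group. For one leg, $\Upsilon_J$ is the full nearby cycles functor $\Psi$, and we write $\cZ_V$. The next statement follows \cite{Ga} and \cite[Section 4]{Sa1}.

\begin{proposition}\label{prop:fusion}
The functors $\cZ_{J,W}$ are $t$-exact. For $\zeta\colon J\to J'$, the base change map $\cZ_{J,W}\to\cZ_{J',W^\zeta}$ is an isomorphism. There are associative isomorphisms
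\begin{equation}\label{eq:conv}
\cZ_{J,W}(\cK)*\cZ_{J',W'}(\cK')\cong\cZ_{J\sqcup J',W\boxtimes W'}(\cK*\cK'),
\end{equation}
compatible with these maps and with inertia.
\end{proposition}

\begin{proof}
The functor $\Upsilon_J$ commutes with proper pushforward and smooth pullback. It commutes with exterior products by the K\"unneth formula for $Rj_*$ over $k$. Consider chains of two modifications, the first at $\bar v$ and the legs in $J$, the second at $\bar v$ and the legs in $J'$. The stack of such chains is smooth locally a product, and is ind-proper over $\Hk_{J\sqcup J'}$. Away from $v$, the twisted product of $\mathcal{S}_W\boxtimes\cK$ and $\mathcal{S}_{W'}\boxtimes\cK'$ pushes forward to $\mathcal{S}_{W\boxtimes W'}\boxtimes(\cK*\cK')$. This gives \eqref{eq:conv}, and longer chains give associativity.

For the base change map we may take $J'$ to be a point and $W$ to be an exterior product. On the stack of chains with one leg in each step, the map is the K\"unneth map for nearby cycles over a trait. This is an isomorphism by \cite[Th\'eor\`eme 4.7]{Il}. Exactness now follows from that of $\Psi$.
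\end{proof}

The next computation follows \cite{AB,HR}.

\begin{lemma}\label{lem:class}
Wild inertia acts trivially on $\cZ_V$. Let $Z_V^\alpha\in\cH_{\theta,\theta}$ be the generalized $\alpha$-eigenspace of $\gamma$ on $\cZ_V(L_e)$. Then
\[ [Z_V^\alpha]=\sum_{\nu(s_\theta)=\alpha}\dim V_\nu\cdot\Theta_\nu. \]
\end{lemma}

\begin{proof}
First let $G=T$ and $V=\nu$. The sheaf lives on a $T$-torsor over the trait, which is trivialized by $(t-x)^\nu$. On the generic fiber this trivialization differs by $(-x)^\nu$ from the one that defines the sheaf. So inertia acts on nearby cycles by the Kummer character taking $\gamma$ to $\nu(s_\theta)$.

In general, let $N\subset G$ be the maximal unipotent subgroup with $L^+N\subset\bI$, and put
\[ \mathrm{ct}_w(\cK)=R\Gamma_c(LN\dot w\bI^+/\bI^+,\cK). \]
This orbit meets the Schubert cell of $y$ only if $y\ge w$, and it meets that of $w$ in an affine space. Hence the functors $\mathrm{ct}_w$ are jointly conservative, and jointly injective on Grothendieck groups.

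For dominant $\nu$, convolution with $\Delta_{t^\nu}$ is translation by $t^\nu$ followed by averaging over $L^+N/t^\nu L^+Nt^{-\nu}$. It follows that, for every $\nu$, the class $\mathrm{ct}_w(\Theta_\nu)$ vanishes unless $w=t^\nu$. In that case it is the class of $\Lambda[-d](-d/2)$, with $d=\langle2\rho,\nu\rangle$.

Trivializing the first bundle gives a degeneration of $\mathrm{Gr}_G\times LG/\bI^+$ to $LG/\bI^+$. Let $\mathbb{G}_m$ act on it by a regular dominant cocharacter $\kappa$ on the left and by $(w^{-1}\kappa)^{-1}$ on the right. Our sheaves are equivariant if $\kappa$ is sufficiently divisible, and $\mathrm{ct}_w$ is the stalk at $\dot w$ of hyperbolic localization. The fixed locus through $\dot w$ is a translate of the corresponding family for $T$. Hyperbolic localization commutes with nearby cycles \cite[Theorem 3.3]{Ri}, and on the generic fiber it is computed by the weight functors of geometric Satake. Thus $\mathrm{ct}_w\cZ_V(L_e)$ vanishes unless $w=t^\nu$, when it is $V_\nu[-d](-d/2)$ with inertia acting as for $T$. This proves the formula, and the tameness of $\cZ_V(L_e)$. Tameness in general follows from \eqref{eq:conv}.
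\end{proof}

We recall the framed excursion operators of Lafforgue and Zhu \cite{LZ}. Let $f\colon\hG\to\Hom(V,V')$ be a morphism that is equivariant for conjugation. It can be written as $f(g)=\xi\circ(g,1)\circ x$, where $W\in\Rep(\hG^2)$ and the maps $x\colon V\to W$ and $\xi\colon W\to V'$ are equivariant for the diagonal. Using fusion, set
\[ F_f=\xi\circ(\gamma,1)\circ x\colon\cZ_V\to\cZ_{V'}. \]
It is a formal consequence of Proposition~\ref{prop:fusion} that $F_f$ depends only on $f$ and is compatible with composition and tensor products. So the monoidal category of equivariant modules $\cO(\hG)\otimes V$ acts on $\cH_{\theta,\theta'}$, and the tautological automorphism acts by $\gamma$.

For a perverse sheaf $\cK$, consider the $f\colon\hG\to V$ for which $F_f\colon\cK\to\cZ_V\cK$ vanishes. Their coordinates span a $\hG$-stable ideal $\mathfrak{a}(\cK)\subset\cO(\hG)$. By complete reducibility, $F_f$ vanishes on $\cK$ exactly when all coordinates of $f$ lie in $\mathfrak{a}(\cK)$.

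\begin{theorem}\label{thm:ideal}
If $L$ is a simple object in the cell $c$, then $\mathfrak{a}(L)$ is the ideal of $\overline{\cC_c}$.
\end{theorem}

For trivial $\theta$ this is a form of the main result of \cite{Bez}, from which we take the use of weights.

\begin{proof}
\emph{Step 1: the ideal is that of a single class.} Each $F_f\colon L\to\cZ_VL$ is zero or injective. If $F_f$ and $F_{f'}$ are injective, so is $F_{f\otimes f'}$, since $\cZ_V$ is exact. Thus a product of $\hG$-stable ideals lies in $\mathfrak{a}(L)$ only if one of the factors does. The minimal primes over $\mathfrak{a}(L)$ are stable, because $\hG$ is connected. Hence $\mathfrak{a}(L)$ is prime.

Invariant functions act on $L$ by scalars, and a fiber of $\hG\to\hG/\!/\hG$ contains finitely many classes. So $\mathfrak{a}(L)$ is the ideal $\mathfrak{a}$ of the closure of one class $\cC$. By \eqref{eq:conv} and exactness, $L'\le L$ implies $\mathfrak{a}(L)\subset\mathfrak{a}(L')$. Thus $\cC$ depends only on the cell. We may therefore take $L=L_w$ with $w\in\tW_\theta$, and let $c$ denote the two-sided cell of $w$ in $\tW_\theta$.

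\emph{Step 2: the centralizer acts.} Choose $g_0\in\cC$, with Jordan decomposition $s_0u_0$ and centralizer $Z$. Take the category of perverse sheaves whose constituents $L_y$ have $y\in\tW_\theta$ and $y\le c$, and form its Serre quotient by the $L_y$ with $y<c$. The functors $\cZ_V$ act on the quotient by Lemma~\ref{lem:class}. Let $\mathcal{A}$ be the full subcategory of objects killed by $\mathfrak{a}$. It contains all simple objects and is stable under subquotients and the $\cZ_V$. The action of free modules extends by right exactness to an action on $\mathcal{A}$ of the equivariant coherent sheaves on $\overline{\cC}$.

We claim that if a complex $\cM'\to\cM\to\cM''$ of such sheaves is exact over $\cC$, then it becomes exact when applied to an object of $\mathcal{A}$. Over $\cC$ its terms are vector bundles and its differentials $d$ have constant rank. So it splits on a principal open subset of $\overline{\cC}$ contained in $\cC$. Clearing denominators gives maps $e\colon\cM\to\cM'$ and $e'\colon\cM''\to\cM$ and a nonzero function $b$ with $de+e'd=b$. Let $V^*$ be the representation spanned by the translates of $(e,e',b)$. We obtain equivariant maps
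\[ \cM\to V\otimes\cM',\qquad \cM''\to V\otimes\cM,\qquad f\colon\cO\to V\otimes\cO \]
satisfying the same identity, with $f\ne0$ on $\overline{\cC}$. Hence $F_f$ vanishes on the homology. But $F_f$ is injective on every simple object of $\mathcal{A}$, so the homology is zero.

The action therefore factors through an exact action of the category of equivariant sheaves on $\cC$, which is $\Rep(Z)$. By rigidity each representation acts by an exact functor. In particular the representation ring $K_0(\Rep Z)$ acts on $K_0(\mathcal{A})$.

\emph{Step 3: weights.} Let $V_i^\alpha\in\Rep(Z)$ be the $i$th graded piece of the monodromy filtration of $\log u_0$ on the $\alpha$-eigenspace of $s_0$ in $V$. By Step 2, applying $V^\alpha_i$ to $L_y$ gives the $i$th graded piece of the monodromy filtration on $Z_V^\alpha*L_y$. By Gabber's theorem \cite[\S5.1]{BB}, this filtration is the weight filtration. So in the cell module
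\[ \sum_i z^i\,[V_i^\alpha]\cdot[L_y]=[Z_V^\alpha]\,[L_y]\qquad(y\in c). \]
Apply the form $\delta$ of Theorem~\ref{thm:cells}, use Lemma~\ref{lem:class}, and compare coefficients of $z^i$. We find that $\delta$, as a form on $K_0(\mathcal{A})$, is an eigenvector of $[V_i^\alpha]$ with eigenvalue
\[ n_i^\alpha(V)=\sum_{\nu(s_\theta)=\alpha,\ \langle\nu,h\rangle=i}\dim V_\nu. \]

These eigenvalues define a character of the subring of $K_0(\Rep Z)$ generated by the $[V_i^\alpha]$. This subring contains the image of $K_0(\Rep\hG)$, over which $K_0(\Rep Z)$ is finite \cite{Se}. So the character extends to $K_0(\Rep Z)$, and is the trace at a semisimple element $g\in Z$. Summing over $i$ and $\alpha$ gives $\mathrm{tr}(g,V)=\dim V$ for all $V$. Hence $g=1$ and $\dim V_i^\alpha=n_i^\alpha(V)$.

Let $h_0$ be a Jacobson--Morozov cocharacter of $u_0$ in $Z_{\hG}(s_0)^\circ$. We may assume that $s_0$ and $h_0$ lie in $\widehat{T}$. We have shown that $s_0h_0(z)$ and $s_\theta h(z)$ are conjugate for all $z\in\Lambda^\times$. A single element of the Weyl group works for infinitely many $z$, and hence for all $z$. So $(s_0,h_0)$ is conjugate to $(s_\theta,h)$. A unipotent class of $\hH$ is determined by its cocharacter, and therefore $\cC=\cC_c$.
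\end{proof}

\section{Framed excursion operators on shtukas with a fixed leg}\label{sec:shtukas}

Fix a level away from $v$ and a cocompact central lattice $\Xi$ as in \cite{Laf}. All stacks of shtukas are taken modulo $\Xi$. Let $H_{J,W}$ be their compactly supported cohomology with level $Q^+$ at $v$ and coefficients $\mathcal{S}_W$. We write $H_V$ when there is one leg, so that $H_{\mathbf{1}}$ is the space of compactly supported automorphic functions. By Xue \cite{Xue}, the cohomology sheaves are ind-lisse away from the level, and $H_{J,W}$ carries an action of the $J$th power of the Weil group for $W\in\Rep(({}^LG)^J)$. These actions are compatible with fusion.

For a tuple $\ug=(\gamma_1,\dots,\gamma_n)$ in the Weil group of $K$, put $X_{\ug}=\prod_i\hG\gamma_i\subset({}^LG)^n$. The framed operators make $\bigoplus_VH_V\otimes V^*$ an equivariant $\cO(X_{\ug})$-module, where $V$ runs over the irreducible representations of $\hG$ \cite{LZ}. Invariant functions act on $H_{\mathbf{1}}$ by the usual excursion operators. For $\varphi\in H_{\mathbf{1}}$, let $\Supp_{\ug}(\varphi)\subset X_{\ug}$ be the zero set of the annihilator of $\varphi$. It is $\hG$-stable, and its points satisfy every group relation satisfied by $\ug$. The support for a subtuple is the closure of the projection of $\Supp_{\ug}(\varphi)$.

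\begin{lemma}\label{lem:support}
If $0\ne\varphi\in\mathfrak{H}_\sigma$, then $\Supp_{\ug}(\varphi)$ contains $\sigma(\ug)$ and lies in the fiber of $X_{\ug}\to X_{\ug}/\!/\hG$ through that point.
\end{lemma}

\begin{proof}
The second assertion holds because $\mathfrak{H}_\sigma$ is a generalized eigenspace of the excursion operators. For the first, enlarge $\ug$ so that $\sigma(\ug)$ generates a Zariski dense subgroup of the image of $\sigma$. Since $\sigma$ is semisimple, the orbit of $\sigma(\ug)$ is then closed \cite[\S11]{Laf}. It therefore lies in every nonempty closed stable subset of its fiber.
\end{proof}

Let $\Sht_J$ classify legs $(x_j)_{j\in J}$ near $\bar v$, an $\mathcal{I}$-bundle $\mathcal{E}$ with the chosen level structure, and an isomorphism $\mathcal{E}\cong{}^\tau\mathcal{E}$ away from the legs and $\bar v$. This is a stack of shtukas with one extra leg, fixed at $\bar v$. Its fiber over $(\bar v,\dots,\bar v)$ is $\Sht_\varnothing$. On bounded parts, the map to $\Hk_J$ is smooth after truncating the positive loop group, by the local model theorem \cite{AH}.

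The $T$-torsor of ${}^\tau\mathcal{E}$ at $\bar v$ is the pushout of that of $\mathcal{E}$ along $\Fr$. When $\deg v>1$, one sees this by passing through the other points above $v$. Consequently, balanced twisted sheaves pull back to ordinary sheaves on $\Sht_J$.

\begin{proposition}\label{prop:can}
Let $L$ be balanced and supported on $\bQ$. There are isomorphisms
\[ \mathrm{can}\colon H_c^*(\Sht_\varnothing,\cZ_{J,W}L)\to(H_{J,W}\otimes R^*(L))^{\sM(\Fq)} \]
that are natural in $W$ and compatible with fusion and with $I_E^J$. In particular, they commute with the operators $F_f$.
\end{proposition}

\begin{proof}
Let $\Cht_{Q,J}$ be the stack of shtukas for the model $Q$ at $v$, without the extra leg. The bundle of Borel subgroups of $\sM$ at $\bar v$ is proper over $\Cht_{Q,J}$. It is a closed substack of $\Sht_J$ containing the support of $\mathcal{S}_W\boxtimes L$. Where the legs avoid $v$, Lang's theorem identifies it with
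\[ \Cht_{Q^+,J}\times^{\sM(\Fq)}\sM/\mathsf{B}. \]
There $\mathcal{S}_W\boxtimes L$ pushes forward to the tensor product of $\mathcal{S}_W$ with the local systems attached to $R(L)$. So the target of $\mathrm{can}$ is the cohomology of $\mathcal{S}_W\boxtimes L$ on the geometric generic fiber of $\mathfrak{p}\colon\Sht_J\to C^J$.

By smooth base change, the source is the cohomology of $\Upsilon_J(\mathcal{S}_W\boxtimes L)$ formed on $\Sht_J$. On each Harder--Narasimhan truncation, the transformation $R\mathfrak{p}_!Rj_*\to Rj_*R\mathfrak{p}_!$ maps the source to sections over $B_J^\circ$ of the cohomology sheaves of $R\mathfrak{p}_!$. Taking germs and passing to the limit defines $\mathrm{can}$. The construction is $I_E^J$-equivariant. It respects fusion because $B_J^\circ$ is irreducible and the germs of a section are compatible with specialization.

It remains to prove bijectivity for one leg. Eteve and Xue \cite{EX} prove that nearby cycles commute with $R\mathfrak{p}_!$ for the tensor product of a Satake sheaf with the direct image of the constant sheaf from any level cover. This extends the theorem of \cite{Sa1}. After the proper pushforward to $\Cht_{Q,J}$, our sheaf is a sum of shifts of direct summands of such a tensor product.
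\end{proof}

\begin{corollary}\label{cor:bound}
If $\varphi\in H_{\mathbf{1}}$ is $\chi$-isotypic, then $\Supp_\gamma(\varphi)\subset\overline{\cC_\chi}$. Also $\Supp_\beta(\varphi)\subset\{1\}$ for every $\beta$ in wild inertia.
\end{corollary}

\begin{proof}
Take $L$ as in Theorem~\ref{thm:families}(2). If $f$ vanishes on $\cC_\chi$, then $F_f$ vanishes on $L$ by Theorem~\ref{thm:ideal}. It therefore vanishes on $(H_{\mathbf{1}}\otimes R^*(L))^{\sM(\Fq)}$. Since $\chi^\vee$ occurs in $R^*(L)$, we get $F_f\varphi=0$. The same argument applies to $\beta$, which acts trivially on each leg of $\cZ_{J,W}$ by Lemma~\ref{lem:class} and \eqref{eq:conv}.
\end{proof}

\section{Nonvanishing via shtukas on the projective line}\label{sec:line}

We place the local group at the point $0$ of $C=\mathbb{P}^1_{\Fq}$, and put an opposite parahoric at $\infty$. Related level structures are used in \cite{HNY,GHS}.

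The group $G$ is a twist of a pinned split group by an automorphism $\Ad(\dot\omega)\circ\epsilon$. Here $\epsilon$ is a pinned automorphism of finite order, and $\dot\omega\in G_{\mathrm{ad}}(\Fq[t^{\pm1}])$ normalizes the torus and has length zero. This automorphism has finite order, so it defines a form of the split group over $\mathbb{G}_m$. It preserves $\bI$ and the opposite Iwahori at $\infty$. We may assume that $\bQ$ is standard. The opposite parahoric $\bQ^-$ at $\infty$ has the same reductive quotient $\sM$. We take the level at $\infty$ to be its pro-unipotent radical, and impose no level on $\mathbb{G}_m$.

\begin{theorem}\label{thm:sharp}
For this global group and every $\chi$, there is a $\chi$-isotypic function $\varphi\in H_{\mathbf{1}}$ with $\Supp_\gamma(\varphi)=\overline{\cC_\chi}$.
\end{theorem}

Fix $\mathbf{c}$, $a$ and $L\in\cH_{\theta,\theta'}$ as in Theorem~\ref{thm:families}, and let $c\supset\mathbf{c}$ be the affine cell. Let $\Bun$ be the neutral component of the stack of bundles with level $(\bQ^-,\bQ)$. We only consider shtukas over this component, so $\Xi$ plays no role. By the Birkhoff decomposition \cite[\S1]{HNY}, every quasi-compact open substack of $\Bun$ has finitely many points. The trivial bundle is an open substack $\mathcal{U}_0=B\sM$.

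Let $\mathcal{Y}\subset\Bun$ be locally closed and quasi-compact. Let $\Sht_{\mathcal{Y}}$ be the stack of shtukas of level $(\bQ^-,\bI)$, with only the fixed leg at $0$, whose underlying bundle lies in $\mathcal{Y}$. The $\sM(\Fq)$-torsor at $\infty$ and the representation $\chi$ give a local system $\mathcal{L}_\chi$ on it. Define
\[ \sS_{\mathcal{Y}}(\cK)=R\Gamma_c(\Sht_{\mathcal{Y}},\cK\otimes\mathcal{L}_\chi),\qquad\cK\in\cH_{\theta,\theta'}. \]
If $\cK$ is supported on $\bQ$, then $\sS_{\mathcal{U}_0}(\cK)=R_\chi(\cK)$.

Say that a complex is \emph{$c$-bounded by $m$} if all its constituents are $\le c$, and those in degrees greater than $m$ are $<c$. This property is stable under extensions, direct summands and the shift $[1]$. By the defining property of the $a$-function, convolution with a perverse sheaf on either side increases $m$ by at most $a$.

\begin{lemma}\label{lem:corep}
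There is an object $\cP_{\mathcal{Y}}\in\cH_{\theta,\theta'}$, which is $c$-bounded by $a$, such that $\sS_{\mathcal{Y}}\cong\RHom(\cP_{\mathcal{Y}},-)$. The object $\cP_{\mathcal{U}_0}$ lies in the finite category and is $\mathbf{c}$-bounded by $a$ there.
\end{lemma}

\begin{proof}
By Yoneda's lemma, corepresentable functors are closed under extensions and direct summands.

\emph{Step 1: a second fixed leg.} Let $\bI_\infty\subset\bQ^-$ be the preimage of $\mathsf{B}$. Let $\Sht'_{\mathcal{Y}}\to\Sht_{\mathcal{Y}}$ be the $\sM/\mathsf{U}$-bundle of $\bI_\infty^+$-structures on $\mathcal{E}$. The relative position of this structure and its Frobenius twist allows us to pull back $\mathbb{D}L$. Put
\[ \sS'_{\mathcal{Y}}(\cK)=R\Gamma_c(\Sht'_{\mathcal{Y}},\cK\otimes\mathbb{D}L)[r]. \]
The cohomology of $\mathbb{D}L[r]$ along the fibers is a complex of representations of $\sM(\Fq)$. It is filtered by the complexes $R(L)^*\otimes H_c^{r+i}(T)[-i]$ with $0\le i\le r$. So the lowest degree in which $\chi$ occurs in it is the same as for $R(L)^*$. By Theorem~\ref{thm:families}(2), this degree is $-a'$ with $a'\ge a$. Complexes of representations of a finite group split, so $\sS_{\mathcal{Y}}[a']$ is a direct summand of $\sS'_{\mathcal{Y}}$. It suffices to corepresent $\sS'_{\mathcal{Y}}$ by an object that is $c$-bounded by $2a$.

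\emph{Step 2: the Radon transform.} This step follows \cite{Yun}. The bundles of level $(\bI_\infty,\bI)$ are the $\mathcal{E}_x$ with $x\in\tW$, indexed so that $\mathcal{E}_e$ is open. The automorphism group of $\mathcal{E}_x$ is $T\ltimes U_x$, where $U_x$ is connected unipotent of dimension $\ell(x)$. On twisted sheaves on the stack of these bundles, the affine Hecke category at $0$ acts on the right and the finite category at $\infty$ acts on the left. Let $\mathcal{W}_x$ be the extension by zero of a twisted sheaf of rank one, in degree $0$, on the stratum of $\mathcal{E}_x$.

The group $U_x$ acts simply transitively on the modifications of $\mathcal{E}_x$ of type $x^{-1}$, and these have isomorphism class $\mathcal{E}_e$. Hence $\mathcal{W}_x*\Delta_{x^{-1}}\cong\mathcal{W}_e[\ell(x)]$, that is,
\begin{equation}\label{eq:radon}
\mathcal{W}_x\cong\mathcal{W}_e*\nabla_x[\ell(x)].
\end{equation}

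Fix $y\in\tW$, and consider the functor taking $\cM$ to the stalk of $\mathcal{W}_e*\cM[\ell(y)]$ at $\mathcal{E}_y$. By \eqref{eq:radon} it kills $\nabla_x$ for $x\ne y$. So it is unchanged if $\cM$ is replaced by the $*$-extension of its $!$-restriction to the Schubert cell of $y$. That extension is $\nabla_y*\mathcal{N}$ for a complex $\mathcal{N}$ on $BT$, and the functor takes it to $b^*\mathcal{N}$, where $b\colon\mathrm{pt}\to BT$. Thus
\begin{equation}\label{eq:stalk}
(\mathcal{W}_e*\cM)_{\mathcal{E}_y}[\ell(y)]\cong\RHom(\Delta_y*b_!b^!\Lambda,\cM).
\end{equation}
The complex $b_!b^!\Lambda$ has cohomology $H_i(T)$ in degree $-i$. So $\Delta_y*b_!b^!\Lambda$ is a finite extension of objects $\Delta_y[i]$ with $i\ge0$.

The preimage of $\mathcal{U}_0$ is $\mathsf{B}\backslash\sM/\mathsf{B}$. On it, $\mathcal{W}_e$ is a shift of $\Delta_{w_0}$, where $w_0$ is the longest element for $\sM$. The braid relations give $\Delta_w*\Delta_{w_0}\cong\Delta_{w_0}*\Delta_{w_0ww_0}$ in the finite category. So conjugation by $\Delta_{w_0}$ permutes the standard objects, and also their inverses, the costandard objects. It is therefore $t$-exact. It preserves cells because $\Delta_{w_0}$ is invertible. Hence
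\begin{equation}\label{eq:move}
L^\vee*\mathcal{W}_e\cong\mathcal{W}_e*L'
\end{equation}
for a simple object $L'\in\mathbf{c}$.

\emph{Step 3: the strata.} Stratify $\Sht'_{\mathcal{Y}}$ by the isomorphism class $\mathcal{E}_x$ of the bundle. There are finitely many strata. Put $y=\Fr(x)$, so that $\ell(y)=\ell(x)$. The $\bI^+_\infty$-structure reduces the automorphism group to $U_x$. So the stratum of $x$ is the quotient by $U_x$ of the space of modifications from $\mathcal{E}_x$ to $\mathcal{E}_y$ at $0$ and $\infty$.

Let $\mathcal{D}_x$ be the twisted $!$-pushforward of $\Lambda$ from the point $\mathcal{E}_x$. Viewed as acting on the left, the kernel $\mathbb{D}L$ at $\infty$ is $\mathrm{inv}^*\mathbb{D}L=L^\vee$. By base change, the contribution of the stratum to $\sS'_{\mathcal{Y}}(\cK)$ is
\[ (L^\vee*\mathcal{D}_x*\cK)_{\mathcal{E}_y}[2\ell(x)+r]. \]
The stalk of $\mathcal{D}_x$ is the compactly supported cohomology of $T\ltimes U_x$ with coefficients in a Kummer sheaf. It lies in degrees at least $2\ell(x)+r$. So $\mathcal{D}_x[2\ell(x)+r]$ is zero or a finite extension of objects $\mathcal{W}_x[-i]$ with $i\ge0$. By \eqref{eq:radon}, \eqref{eq:move} and \eqref{eq:stalk}, the contribution is then a finite extension of functors
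\[ \RHom(\Delta_y[i],L'*\nabla_x*\cK)\cong\RHom(\Delta_{x^{-1}}*L'^\vee*\Delta_y[i],\cK),\qquad i\ge0. \]
Now $L'^\vee$ is $c$-bounded by $0$, and the two standard objects are perverse. So the convolution is $c$-bounded by $2a$, as required. For $\mathcal{Y}=\mathcal{U}_0$, the elements $x$ and $y$ lie in the Weyl group of $\sM$, and the same estimate holds in the finite category.
\end{proof}

Let $\sS^i(\cK)$ be the direct limit of the groups $H^i\sS_{\mathcal{U}}(\cK)$ over the quasi-compact open substacks $\mathcal{U}\supset\mathcal{U}_0$.

\begin{proposition}\label{prop:survive}
Let $\phi\in R_\chi^{-a}(L)=H^{-a}\sS_{\mathcal{U}_0}(L)$ be nonzero. For every injection $L\to\cK$ of perverse sheaves in $\cH_{\theta,\theta'}$, the image of $\phi$ in $\sS^{-a}(\cK)$ is nonzero.
\end{proposition}

\begin{proof}
Write $\cP_0=\cP_{\mathcal{U}_0}$. Let $m$ be its top perverse degree, and let $L_1$ be a simple quotient of $\pH^m\cP_0$. Then $R_\chi^{-m}(L_1)\ne0$, so $\mathbf{c}\le L_1$ by Theorem~\ref{thm:families}(1). Lemma~\ref{lem:corep} forces $m\le a$. Therefore the map $\phi\colon\cP_0\to L[-a]$ induces a surjection $\pH^a\cP_0\to L$.

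For $\mathcal{U}\supset\mathcal{U}_0$, excision gives an exact sequence
\[ \pH^a\cP_{\mathcal{U}}\to\pH^a\cP_0\to\pH^{a+1}\cP_{\mathcal{U}\setminus\mathcal{U}_0}. \]
By Lemma~\ref{lem:corep}, $L$ is not a constituent of the last term. So $\pH^a\cP_{\mathcal{U}}\to L$ is nonzero, and it remains nonzero after composition with $L\to\cK$. The image of $\phi$ in $H^{-a}\sS_{\mathcal{U}}(\cK)=\Hom(\cP_{\mathcal{U}},\cK[-a])$ is thus nonzero for every $\mathcal{U}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
By Proposition~\ref{prop:can}, $\sS^*(\cZ_VL)$ is a direct summand of
\[ (H_V\otimes R^*(L)\otimes\chi)^{\sM(\Fq)\times\sM(\Fq)}, \]
compatibly with the $F_f$. Expand the image of $\phi$ in a basis of $R^{-a}(L)\otimes\chi$. The coefficients are finitely many functions $\varphi_j\in H_{\mathbf{1}}$, supported over the trivial bundle. The functions supported there form the regular bimodule of $\sM(\Fq)$. The $\varphi_j$ are $\chi^\vee$-isotypic at $\infty$, and hence $\chi$-isotypic at $0$.

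If $f\colon\hG\to V$ does not vanish on $\cC_\chi$, then $F_f\colon L\to\cZ_VL$ is injective by Theorem~\ref{thm:ideal}. By Proposition~\ref{prop:survive}, some $F_f\varphi_j$ is nonzero. So the union of the supports of the $\varphi_j$ contains the irreducible variety $\overline{\cC_\chi}$, and one of the supports does. The reverse inclusion is Corollary~\ref{cor:bound}.
\end{proof}

\section{Consequences for Langlands parameters}\label{sec:parameters}

\begin{theorem}\label{thm:upper}
Under the hypotheses of Theorem~\ref{thm:main}, $\sigma$ is tame at $v$ and $\sigma(\gamma)\in\overline{\cC_\chi}$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:support} and Corollary~\ref{cor:bound} to a nonzero $\chi$-isotypic function in $\mathfrak{H}_\sigma$.
\end{proof}

We recall three facts about local parameters.

First, $\tau\mapsto\lambda_\tau$ is compatible with the global construction, with normalized induction and with twists by characters \cite{GL,GHS}. For characters that factor through the Kottwitz homomorphism, one sees the last property on a $z$-extension. Such a twist multiplies $\lambda_\tau$ by an unramified central cocycle.

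Second, for a semisimple parameter $\lambda$ put
\[ V_\lambda=\{N\in\operatorname{Lie}\hG:\Ad\lambda(w)N=|w|N\text{ for all }w\in W_E\}. \]
If $(\lambda,N)$ is essentially tempered, then the $Z_{\hG}(\lambda)$-orbit of $N$ is dense in $V_\lambda$. Indeed, $V_\lambda$ lies in the weight two space of an $\mathfrak{sl}_2$-triple through $N$, so the differential of the orbit map is surjective. If $\sigma$ is pure, its Frobenius semisimplified Weil--Deligne parameter at $v$ is essentially tempered \cite[1.8.4]{De}. It is therefore $(\lambda_{\pi_v},N_{\pi_v})$ when $\pi_v$ is supercuspidal.

Third, after an unramified twist, every supercuspidal representation is a local component of a cuspidal representation with irreducible, hence pure, parameter. This is shown in the construction of $N_\tau$ in \cite[\S3]{GHS}.

\begin{theorem}\label{thm:exact}
Let $\tau$ be an irreducible supercuspidal representation of $G(E)$ such that $\tau^{Q^+}$ contains $\chi$. Then $\lambda_\tau$ is tame and $\lambda_\tau(\gamma)\exp(N_\tau)\in\cC_\chi$. If $\tau=\pi_v$ and $\sigma$ is pure, then $\sigma(\gamma)\in\cC_\chi$.
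\end{theorem}

\begin{proof}
Write $\cC(\tau)$ for the class of $\lambda_\tau(\gamma)\exp(N_\tau)$. By \cite{MP}, $Q$ is maximal, $\chi$ is cuspidal, and every irreducible representation $\tau'$ containing $\chi$ is supercuspidal and compactly induced from the normalizer of $Q$. The quotient of this normalizer by $Q$ embeds in the target of the Kottwitz homomorphism. By Clifford theory, $\tau'$ is a twist of $\tau$ by a character of that abelian group. Hence $\cC(\tau')=\cC(\tau)$.

Apply Theorem~\ref{thm:upper} to a globalization of a twist of $\tau$ with pure parameter. This shows that $\lambda_\tau$ is tame and $\cC(\tau)\subset\overline{\cC_\chi}$.

For the other inclusion, take $\varphi$ from Theorem~\ref{thm:sharp}. It generates a cuspidal representation of $G(E)$, so it is a cusp form. Replacing $\varphi$ by one of its components, we may assume that $\varphi\in\mathfrak{H}_{\sigma'}$ for some $\sigma'$. The semisimplification of $\sigma'$ at $0$ is $\lambda_{\tau'}$, for some $\tau'$ containing $\chi$.

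Let $F\in W_E$ be an arithmetic Frobenius element. The projection of $\Supp_{(\gamma,F)}(\varphi)$ to the first factor is stable and dense in $\overline{\cC_\chi}$, so it contains $\cC_\chi$. Choose a point $(su,g)$ of this support, where $su$ is the Jordan decomposition of an element of $\cC_\chi$. The element $F\gamma F^{-1}\gamma^{-q}$ lies in wild inertia. By Corollary~\ref{cor:bound} we get $g\,su\,g^{-1}=(su)^q$, that is,
\[ gsg^{-1}=s^q,\qquad\Ad(g)\log u=q\log u. \]
Since $s$ has finite order, the unipotent part of $g$ commutes with $s$. It also fixes $\log u$. So $(s,g_{ss})$ defines a semisimple tame parameter $\lambda$, and $\log u\in V_\lambda$.

The pair $(s,g_{ss})$ is the semisimplification of $(su,g)$. By Lemma~\ref{lem:support}, it has the same invariants as $(\sigma'(\gamma),\sigma'(F))$. Hence $\lambda$ is conjugate to $\lambda_{\tau'}$. The orbit of $N_{\tau'}$ is dense in $V_{\lambda_{\tau'}}$, and therefore
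\[ \cC_\chi\subset\overline{\cC(\tau')}=\overline{\cC(\tau)}. \]
The two inclusions give $\cC(\tau)=\cC_\chi$. The last assertion follows from the second fact recalled above.
\end{proof}

\begin{corollary}\label{cor:regular}
In Theorem~\ref{thm:exact}, $N_\tau=0$ if and only if $\hH$ is a torus.
\end{corollary}

\begin{proof}
If $\hH$ is a torus, then $u=1$. Conversely, if $u=1$, then $a(\mathbf{c})$ is the number of positive roots of $\hH$, by Theorem~\ref{thm:cells}. The Weyl group of the connected centralizer of $s$ in the dual of $\sM$ has at most that many reflections. So it has exactly that many, and $\mathbf{c}$ is the cell of its longest element. Under Jordan decomposition, $\chi$ then corresponds to the trivial character of this connected centralizer. As $\chi$ is cuspidal, that centralizer is a torus. Thus $a(\mathbf{c})=0$, and $\hH$ has no roots.
\end{proof}

Finally, let $\pi_v$ be any irreducible representation of depth zero. Write its cuspidal support as $(M,\tau\otimes|\cdot|^\nu)$, with $\tau$ unitary and $\nu\in X^*(M)\otimes\mathbb{R}\subset\operatorname{Lie}Z(\widehat{M})$. Then $\tau$ has depth zero \cite{MP}, so it contains a representation $\chi_M$ of the reductive quotient of a parahoric of $M$. Choose $su_M\in\cC_{\chi_M}\subset\widehat{M}$, and let $h_M$ be the neutral element of an $\mathfrak{sl}_2$-triple for $u_M$ that commutes with $s$.

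\begin{corollary}\label{cor:all}
Suppose that $\pi_v$ is tempered, or that it is the component of a cuspidal representation as in Theorem~\ref{thm:main} whose parameter $\sigma$ is pure. Then
\[ h_M+2\nu \]
is the neutral element of a unipotent element $u\in Z_{\hG}(s)^\circ$, which it determines up to conjugacy. In the first case $\lambda_{\pi_v}(\gamma)\exp(N_{\pi_v})$ is conjugate to $su$, and in the second case $\sigma(\gamma)$ is conjugate to $su$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:exact} for $M$, we may write $\lambda_\tau(w)=\lambda_0(w)|w|^{h_M/2}$, where $\lambda_0$ is bounded, commutes with $h_M$, and takes $\gamma$ to $s$. Compatibility with induction gives $\lambda_{\pi_v}(w)=\lambda_0(w)|w|^{h_M/2+\nu}$. In both cases the Weil--Deligne parameter in question is a tempered completion $(\lambda_{\pi_v},N)$. So also $\lambda_{\pi_v}(w)=\lambda_1(w)|w|^{h/2}$, where $h$ is a neutral element for $N$ and $\lambda_1$ is bounded and commutes with $h$. Uniqueness of the polar decomposition of Frobenius gives $h=h_M+2\nu$.
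\end{proof}

\begin{thebibliography}{GHILZ}

\bibitem[AB]{AB} S.~Arkhipov and R.~Bezrukavnikov, \emph{Perverse sheaves on affine flags and Langlands dual group}, Israel J. Math. 170 (2009).

\bibitem[AH]{AH} E.~Arasteh Rad and S.~Habibi, \emph{Local models for the moduli stacks of global $G$-shtukas}, Math. Res. Lett. 26 (2019).

\bibitem[BB]{BB} A.~Beilinson and J.~Bernstein, \emph{A proof of Jantzen conjectures}, Adv. Soviet Math. 16 (1993).

\bibitem[Bez]{Bez} R.~Bezrukavnikov, \emph{On tensor categories attached to cells in affine Weyl groups}, Adv. Stud. Pure Math. 40 (2004).

\bibitem[CF]{CF} S.~Cotner and T.~Feng, \emph{Local Langlands functoriality for Yu's supercuspidals II: Fargues--Scholze's parametrization}, arXiv:2609.16387.

\bibitem[De]{De} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

\bibitem[DLYZ]{DLYZ} G.~Dhillon, Y.~W.~Li, Z.~Yun and X.~Zhu, \emph{Endoscopy for affine Hecke categories}, preprint, 2025.

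\bibitem[Et]{Et} A.~Eteve, doctoral thesis, Paris, 2023.

\bibitem[EX]{EX} A.~Eteve and C.~Xue, \emph{Nearby cycles commute with proper direct image on stacks of shtukas}, arXiv:2409.16474.

\bibitem[Ga]{Ga} D.~Gaitsgory, \emph{Construction of central elements in the affine Hecke algebra via nearby cycles}, Invent. Math. 144 (2001); and \emph{Braiding compatibilities}, appendix to \cite{Bez}.

\bibitem[GHILZ]{GHILZ} I.~Gleason, L.~Hamann, A.~B.~Ivanov, J.~Louren\c{c}o and K.~Zou, \emph{On the schematic and analytic constructions of the local Langlands category}, arXiv:2606.02799.

\bibitem[GHS]{GHS} W.~T.~Gan, M.~Harris and W.~Sawin, \emph{Local parameters of supercuspidal representations}, with an appendix by R.~Beuzart-Plessis, Forum Math. Pi 12 (2024).

\bibitem[GL]{GL} A.~Genestier and V.~Lafforgue, \emph{Chtoucas restreints pour les groupes r\'eductifs et param\'etrisation de Langlands locale}, arXiv:1709.00978.

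\bibitem[HNY]{HNY} J.~Heinloth, B.~C.~Ng\^o and Z.~Yun, \emph{Kloosterman sheaves for reductive groups}, Ann. of Math. 177 (2013).

\bibitem[HR]{HR} T.~Haines and T.~Richarz, \emph{The test function conjecture for parahoric local models}, J. Amer. Math. Soc. 34 (2021).

\bibitem[Il]{Il} L.~Illusie, \emph{Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque 223 (1994).

\bibitem[Laf]{Laf} V.~Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).

\bibitem[LH]{LH} S.~D.~Li-Huerta, \emph{Local-global compatibility over function fields}, arXiv:2301.09711.

\bibitem[Lu84]{Lu84} G.~Lusztig, \emph{Characters of reductive groups over a finite field}, Ann. of Math. Studies 107, 1984.

\bibitem[Lu87]{Lu87} G.~Lusztig, \emph{Cells in affine Weyl groups II}, J. Algebra 109 (1987).

\bibitem[Lu89]{Lu89} G.~Lusztig, \emph{Cells in affine Weyl groups IV}, J. Fac. Sci. Univ. Tokyo 36 (1989).

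\bibitem[Lu94]{Lu94} G.~Lusztig, \emph{Monodromic systems on affine flag manifolds}, Proc. Roy. Soc. London Ser. A 445 (1994).

\bibitem[Lu17]{Lu17} G.~Lusztig, \emph{Non-unipotent representations and categorical centres}, Bull. Inst. Math. Acad. Sinica 12 (2017).

\bibitem[LY]{LY} G.~Lusztig and Z.~Yun, \emph{Endoscopy for Hecke categories, character sheaves and representations}, Forum Math. Pi 8 (2020).

\bibitem[LZ]{LZ} V.~Lafforgue and X.~Zhu, \emph{D\'ecomposition au-dessus des param\`etres de Langlands elliptiques}, arXiv:1811.07976.

\bibitem[MP]{MP} A.~Moy and G.~Prasad, \emph{Jacquet functors and unrefined minimal $K$-types}, Comment. Math. Helv. 71 (1996).

\bibitem[OAI]{OAI} OpenAI, \emph{Temperedness at ramified places for globally generic exceptional groups}, preprint, October 2026, github.com/openai/math.

\bibitem[Ri]{Ri} T.~Richarz, \emph{Spaces with $\mathbb{G}_m$-action, hyperbolic localization and nearby cycles}, J. Algebraic Geom. 28 (2019).

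\bibitem[Sa1]{Sa1} A.~Salmon, \emph{Unipotent nearby cycles and the cohomology of shtukas}, arXiv:2106.04768.

\bibitem[Sa2]{Sa2} A.~Salmon, \emph{Restricted shtukas and $\Psi$-factorizable sheaves}, arXiv:2305.07788.

\bibitem[Se]{Se} G.~Segal, \emph{The representation ring of a compact Lie group}, Publ. Math. IH\'ES 34 (1968).

\bibitem[Xue]{Xue} C.~Xue, \emph{Smoothness of cohomology sheaves of stacks of shtukas}, arXiv:2012.12833.

\bibitem[Yun]{Yun} Z.~Yun, \emph{Weights of mixed tilting sheaves and geometric Ringel duality}, Selecta Math. 14 (2009).

\bibitem[Zhu]{Zhu} X.~Zhu, \emph{Tame categorical local Langlands correspondence}, arXiv:2504.07482.

\end{thebibliography}

\end{document}
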